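\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Squarefree Values of Resultants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the squarefree density conjecture for the resultant of two
integral binary forms of any degrees. When both degrees are at least 2
the density is $0.3257\ldots$, and our error term has the best possible
exponent. Nguyen and Ray \cite{NR} had obtained a lower bound for two
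quadratic forms, with a weaker notion of density. We also show that the
resultant of $\nu+1$ forms in $\nu+1$ variables is $k$-free with the
expected density for all $k\ge(\nu+1)!$, whatever the degrees. The
sharp error term comes from an inequality for the successive minima of
an ideal, which we obtain from a square matrix of Sylvester type.
\end{abstract}

\section{Introduction}

Let $f$ and $g$ be binary forms of degrees $m$ and $n$ with integer
coefficients:
\[ f=\sum_{i=0}^m a_ix^iy^{m-i},\qquad g=\sum_{i=0}^n b_ix^iy^{n-i}. \]
Their resultant $\Res(f,g)$ is an irreducible polynomial of degree
$m+n$ in the $N=m+n+2$ coefficients \cite{GKZ}. The \emph{height} $|f|$
is the largest absolute value of a coefficient of $f$. An integer is
\emph{$k$-free} if it is not divisible by the $k$-th power of any
prime.

\begin{definition}
A polynomial $R\in\Z[z_1,\dots,z_N]$ has the \emph{expected density of
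$k$-free values} if
\[ \lim_{H\to\infty}
\frac{\#\{z\in\Z^N\cap[-H,H]^N : R(z)\text{ is $k$-free}\}}{(2H)^N}
=\prod_p\Bigl(1-\frac{c_p}{p^{kN}}\Bigr), \]
where $c_p$ is the number of zeros of $R$ in $(\Z/p^k\Z)^N$.
\end{definition}

It is conjectured that every polynomial without repeated factors has
the expected density of squarefree values; see \cite[\S1.3]{Bh}. Poonen
\cite{Po} deduced a version of this from the $abc$ conjecture. His boxes
have one side much longer than the others, so even the conditional
theorem does not give the limit above.

In one variable the conjecture is known for cubics, by Hooley
\cite{Ho}, and a recent preprint \cite{OA} treats quartics. Greaves
\cite{Gr} proved it for binary forms of degree at most 6, and Xiao
\cite{Xi} extended his method to decomposable forms of degree at most
$2N+2$. Among the classical polynomials of elimination theory, it holds
for determinants (see \cite{OS}) and for several discriminants treated
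by Bhargava \cite{Bh}. Bhargava, Shankar, and Wang \cite{BSW1,BSW2}
proved it for the discriminant of a binary form of any degree $n$. Their
error term saves $H^{1/(5n)}$ for odd $n$ and $H^{1/(88n^6)}$ for even
$n$.

For the resultant, the closest earlier work that we know is by Nguyen
and Ray \cite{NR}. They show that, in a weak box density, more than
$32.7\%$ of rational maps of degree 2 have squarefree resultant. We
settle the conjecture for the resultant in all degrees.

\begin{theorem}\label{thm:pairs}
Let $m,n\ge2$. For every $\epsilon>0$, the number of pairs with
$|f|,|g|\le H$ and $\Res(f,g)$ squarefree is
\[ C\,(2H)^N+O(H^{N-1+\epsilon}), \]
where
\[ C=\prod_p\Bigl(1-\frac1{p^2}\Bigr)
\Bigl(1-\frac1{p^2}-\frac1{p^3}+\frac1{p^4}\Bigr)=0.3257\ldots. \]
\end{theorem}

The exponent $N-1$ cannot be lowered, since the count is constant while
$H$ runs between consecutive integers.

For fixed $f$ the resultant is a decomposable form in $g$, which is the
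setting of \cite{Xi}. The difficulty is that the coefficients of this
form are as large as $H^n$, so we need uniformity in $f$. We obtain it
for every irreducible $f$.

\begin{theorem}\label{thm:fixed}
Let $2\le m\le n$, and let $f$ be primitive and irreducible with
$|f|\le H$. Let $\rho_f(p)$ be the density of forms $g$ with
$p^2\mid\Res(f,g)$. The number of $g$ with $|g|\le H$ and $\Res(f,g)$
squarefree is
\[ (2H)^{n+1}\prod_p(1-\rho_f(p))+O(H^{n+\epsilon}), \]
where the implied constant depends only on $n$ and $\epsilon$.
\end{theorem}

\begin{example}
A rational map $\mathbb{P}^1\to\mathbb{P}^1$ of degree $d\ge2$ over
$\Q$ is given, up to sign, by two forms of degree $d$ with nonzero
resultant whose $2d+2$ coefficients are coprime. Such pairs have density
$1/\zeta(2d+2)$, and they include all pairs with squarefree resultant.
So when the maps are ordered by height, the proportion with squarefree
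resultant is $\zeta(2d+2)\,C$. For $d=2$ this is about $33.14\%$.
\end{example}

Without error terms, we can also handle more variables.

\begin{theorem}\label{thm:multi}
Let $R$ be the resultant of $\nu+1\ge2$ forms in $\nu+1$ variables, of
degrees $d_0\ge\dots\ge d_\nu\ge1$. Then $R$ has the expected density of
$k$-free values for every $k\ge(\nu+1)!$. If
$d_0\ge2d_1+d_2+\dots+d_\nu$, this holds for every $k\ge2$.
\end{theorem}

The case $\nu=1$ covers the linear forms excluded from Theorem
\ref{thm:pairs}. For $\nu\ge2$ and general degrees we do not reach
$k=2$.

We take from Greaves \cite{Gr} and Xiao \cite{Xi} the idea of covering
the bad points by lattices and counting their short vectors with the
divisor bound. Theorem \ref{thm:multi} also uses Ekedahl's sieve
\cite{Ek}.

Section \ref{s:prelim} collects facts about lattices and describes the
condition $p^2\mid\Res(f,g)$ by ideals. The central estimate, for large
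square divisors, is stated in Section \ref{s:large}. Section
\ref{s:small} treats small square divisors, and Section \ref{s:sieve}
deduces Theorems \ref{thm:pairs} and \ref{thm:fixed}. We prove the
central estimate in Section \ref{s:sylvester} and Theorem
\ref{thm:multi} in Section \ref{s:multi}. Section \ref{s:future} lists
some questions that remain.

\section{Lattices and Ideals}\label{s:prelim}

Throughout, $H\ge2$, the letter $q$ denotes a positive squarefree
integer, and $\tau$ is the divisor function. Irreducible means
irreducible over $\Q$. Implied constants may depend on degrees,
dimensions, and $\epsilon$, and $\epsilon$ may change from line to line.

For a lattice $L$ in a Euclidean space, let $Z(L,h)$ be the number of
nonzero vectors of length at most $h$. Parts (a) and (b) below are
classical \cite{Ca}, and (c) is a case of \cite[Theorem 1.3]{BW}.

\begin{proposition}\label{p:lattice}
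Let $L$ have rank $r$ and successive minima
$\lambda_1\le\dots\le\lambda_r$.
\begin{itemize}
\item[(a)] We have $\lambda_1\cdots\lambda_r\asymp\det L$.
\item[(b)] There is a basis $e_1,\dots,e_r$ with
$\|\sum t_ie_i\|\asymp\max_i|t_i|\lambda_i$. In particular,
$Z(L,h)\asymp\prod_i\max(1,h/\lambda_i)$ for $h\ge\lambda_1$.
\item[(c)] If $L\subset\mathbb{R}^r$, then
\[ \#(L\cap[-Y,Y]^r)=\frac{(2Y)^r}{\det L}
+O\Bigl(\sum_{i=0}^{r-1}\frac{Y^i}{\lambda_1\cdots\lambda_i}\Bigr). \]
\end{itemize}
\end{proposition}

\begin{lemma}\label{l:project}
Let $U\subset\Z^a$ be a sublattice whose successive minima are $O(H)$,
and suppose $\Lambda=\Z^a/U$ is free of rank $r$. Identify $\Lambda$
with the orthogonal projection of $\Z^a$ to $U^\perp$. Then
$\det\Lambda=1/\det U$, and
\[ Z(\Lambda,h)\ll h^r\det U\qquad\text{for }h\ge1. \]
Each element of $\Lambda$ has $O(H^{a-r}/\det U)$ preimages in
$[-H,H]^a$.
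\end{lemma}

\begin{proof}
For the determinant, extend a basis of $U$ to one of $\Z^a$. The images
of the standard basis vectors span $\Lambda$, so its minima are at most
1. Two preimages in the cube differ by a vector of $U$ of length $O(H)$.
Now apply parts (a) and (b) above to $\Lambda$ and to $U$.
\end{proof}

By compactness, $|\phi\psi|\asymp|\phi||\psi|$ for real forms of bounded
degree.

\begin{lemma}\label{l:reducible}
Let $m\ge2$. All but $O(H^{m+\epsilon})$ of the forms of degree $m$ and
height at most $H$ are irreducible.
\end{lemma}

\begin{proof}
Write a nonzero reducible form as $\phi\psi$, with integral factors of
degrees $i\ge j\ge1$. The number of choices is
$\ll\sum_{0<|\psi|\ll H}(H/|\psi|)^{i+1}\ll H^{i+1}\log H$, and
$i+1\le m$.
\end{proof}

We will also use two sums. For an integer $b\ne0$, a real $Q>0$, and
$0\le\epsilon\le1/2$, grouping the terms by $\gcd(q,b)$ gives
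\begin{equation}\label{e:gcd}
\sum_{q\le Q}\frac{\gcd(q,b)}q\ll\tau(b)\log(2+Q),\qquad
\sum_{q>Q}\frac{\gcd(q,b)}{q^{2-\epsilon}}\ll\frac{\tau(b)}{Q^{1-\epsilon}}.
\end{equation}

From here through Section \ref{s:sylvester} we assume $m,n\ge2$. Let
$S=\Z[x,y]$, with graded pieces $S_t\cong\Z^{t+1}$. A bar denotes
reduction modulo a prime $p$. Recall that $\Res(f,g)$ is the determinant
of the map $(\phi,\psi)\mapsto\phi f+\psi g$ from
$S_{n-1}\oplus S_{m-1}$ to $S_{m+n-1}$. It is prime to $p$ exactly when
$\bar f$ and $\bar g$ are coprime.

\begin{lemma}\label{l:local}
If $\bar f$ and $\bar g$ have a common factor of degree at least 2, then
$p^2\mid\Res(f,g)$. Suppose instead that their greatest common divisor
is $x$, and write $f=xf_1+\alpha y^m$ and $g=xg_1+\beta y^n$. Then, for
suitable signs,
\[ \Res(f,g)\equiv
\bigl(\pm\alpha\,g_1(0,1)\pm\beta f_1(0,1)\bigr)\Res(f_1,g_1)
\pmod{p^2}. \]
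Here $\Res(f_1,g_1)$ is prime to $p$, and so is at least one of
$f_1(0,1)$ and $g_1(0,1)$.
\end{lemma}

\begin{proof}
In the first case the map above has corank at least 2 modulo $p$. In the
second, $p$ divides $\alpha$ and $\beta$, and $\bar f_1,\bar g_1$ are
coprime. Regard the resultant as a polynomial in $\alpha$ and $\beta$.
At $\alpha=0$ it equals $\pm\beta\Res(f_1,g)$, which is
$\pm\beta f_1(0,1)\Res(f_1,g_1)$ modulo $\beta^2$. The term linear in
$\alpha$ is found in the same way.
\end{proof}

Let $\rho(q)$ be the density of pairs $(f,g)$ with $q^2\mid\Res(f,g)$.
For fixed $f$, let $\rho_f(q)$ be the density of such $g$. Both
functions are multiplicative.

\begin{corollary}\label{c:density}
We have $1-\rho(p)=(1-p^{-2})(1-p^{-2}-p^{-3}+p^{-4})$.
\end{corollary}

\begin{proof}
The reciprocal of the zeta function of $\mathbb{P}^1$ over $\F_p$ is
$(1-t)(1-pt)$. So by M\"obius inversion, two binary forms over $\F_p$ of
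given positive degrees are coprime with probability
$\omega=(1-p^{-2})(1-p^{-1})$. The greatest common divisor of $\bar f$
and $\bar g$ is therefore linear with probability $(p+1)p^{-2}\omega$.
In that case Lemma \ref{l:local}, after a change of variables in
$\mathrm{SL}_2(\Z)$, shows that $p^2\nmid\Res(f,g)$ with probability
$1-p^{-1}$. Hence $1-\rho(p)=\omega(1+p^{-1}-p^{-3})$.
\end{proof}

\begin{definition}
Let $f$ be primitive and irreducible, with discriminant $\Delta$. The
\emph{basic ideals} of $f$ at $p$ are the following homogeneous ideals
of $S$. Here $w\in\Z^2$ is a primitive vector with $p^2\mid f(w)$.
\begin{itemize}
\item[I.] $(p,\phi)$, where $\bar\phi$ divides $\bar f$ and has degree
at least 2.
\item[II.] The ideal of forms $g$ with $p^2\mid g(w)$, where $\bar w$ is
a simple root of $\bar f$.
\item[III.] The ideal of forms $g$ with $p\mid g(w)$, where $\bar w$ is
a multiple root of $\bar f$.
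\end{itemize}
Let $\mathcal{A}(q)$ be the set of intersections formed by choosing one
basic ideal at each prime dividing $q$.
\end{definition}

\begin{proposition}\label{p:ideals}
For $g\in S_n$, we have $q^2\mid\Res(f,g)$ if and only if $g$ lies in
some $\fa\in\mathcal{A}(q)$. There are $O(1)$ basic ideals at each
prime, so $\#\mathcal{A}(q)\ll q^\epsilon$. Each $\fa\in\mathcal{A}(q)$
contains $f$ and $q^2$, and
\[ [S_t:\fa_t]\ge q^2/\gcd(q,\Delta)\qquad\text{for all }t\ge1. \]
\end{proposition}

\begin{proof}
We may assume $q=p$. By Hensel's lemma each simple root in
$\mathbb{P}^1(\F_p)$ gives exactly one ideal of type II, so the number
of basic ideals is bounded. In each positive degree, types I and II have
index at least $p^2$. Type III has index $p$ and occurs only if
$p\mid\Delta$.

If $\bar f$ and $\bar g$ are coprime, both conditions in the first claim
fail. If they share a factor of degree at least 2, both hold. Otherwise
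their greatest common divisor is linear. Lift its root to a primitive
vector $w$, choosing $p^2\mid f(w)$ if it is a simple root of $\bar f$.
Move $w$ to $(0,1)$ by $\mathrm{SL}_2(\Z)$ and apply Lemma
\ref{l:local}, with $\alpha=f(w)$ and $\beta=g(w)$. At a simple root,
$p^2\mid\Res(f,g)$ is equivalent to $p^2\mid\beta$, which is type II. At
a multiple root it is equivalent to $p^2\mid\alpha$, which is type III.
\end{proof}

\begin{example}
Let $f=x^2+9y^2$ and $n=2$, so that $\Res(f,g)=(b_0-9b_2)^2+9b_1^2$. At
$p=5$ the basic ideals are $(5,f)$ and the two ideals given by
$25\mid g(\pm4,1)$. At $p=3$ there is an ideal of type III with
$w=(0,1)$, and indeed $9\mid\Res(f,g)$ exactly when $3\mid b_0$.
\end{example}

\section{Bound for Large Moduli}\label{s:large}

Define
\[ M_f(q,Y)=\#\{g\in S_n : |g|\le Y,\ \Res(f,g)\ne0,\
q^2\mid\Res(f,g)\}. \]
Suppose $f=\kappa f_0$ with $f_0$ primitive. Since
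$\Res(f,g)=\kappa^n\Res(f_0,g)$ and $n\ge2$, we have
\begin{equation}\label{e:content}
M_f(q,Y)=M_{f_0}(q_0,Y),\qquad \rho_f(q)=\rho_{f_0}(q_0),\qquad
q_0=q/\gcd(q,\kappa).
\end{equation}
Each $q_0$ comes from at most $\tau(\kappa)$ values of $q$.

The moduli $q$ that occur for $|f|,|g|\le H$ may be as large as
$H^{(m+n)/2}$, far beyond the side of the box. The following estimate
covers the whole range. It is proved in Section \ref{s:sylvester}.

\begin{theorem}\label{thm:tail}
Let $2\le m\le n$, and let $f$ be irreducible with content $\kappa$ and
$|f|\le H$. For every $Q>0$,
\[ \sum_{q>Q}M_f(q,H)\ll H^{n+\epsilon}\Bigl(\frac{\kappa H}Q+1\Bigr). \]
\end{theorem}

\begin{corollary}\label{c:tail}
The number of pairs with $|f|,|g|\le H$ whose resultant is nonzero and
divisible by $q^2$ for some $q>Q$ is
$O(H^{N+\epsilon}/Q+H^{N-1+\epsilon})$.
\end{corollary}

\begin{proof}
By symmetry assume $m\le n$. Lemma \ref{l:reducible} disposes of the $f$
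that are not irreducible. Sum Theorem \ref{thm:tail} over the others,
noting that their contents add up to
$O\bigl(\sum_{\kappa\le H}\kappa(H/\kappa)^{m+1}\bigr)=O(H^{m+1})$.
\end{proof}

\section{Small Moduli}\label{s:small}

In this section we do not assume $m\le n$, because we will later
exchange the roles of the two forms.

\begin{proposition}\label{p:small}
If $f$ is irreducible and $Y\ge2$, then
\[ \sum_{q\le Y}\bigl|M_f(q,Y)-\rho_f(q)(2Y)^{n+1}\bigr|
\ll Y^n(Y|f|)^\epsilon. \]
\end{proposition}

\begin{proof}
By (\ref{e:content}) we may assume $f$ is primitive. The forms $g$ with
$\Res(f,g)=0$ are multiples of $f$, so they lie in a subspace of
codimension at least 2. Including them changes each count by
$O(Y^{n-1})$, which is acceptable.

Apply inclusion--exclusion to the basic ideals at each $p\mid q$. This
writes the indicator function of $q^2\mid\Res(f,g)$ as a signed sum of
indicator functions of $O(q^\epsilon)$ lattices $L\subset S_n$. Each $L$
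contains $q^2S_n$ and lies in a basic ideal at every $p\mid q$. Its
successive minima satisfy $1\le\lambda_i\le q^2$. In Proposition
\ref{p:lattice}(c) the main terms add up to $\rho_f(q)(2Y)^{n+1}$, and
the error for $L$ is $O(Y^{n-1}+Y^n/(\lambda_1\cdots\lambda_n))$. So it
is enough to show
\begin{equation}\label{e:minima}
\sum_{q\le Y}\sum_L\frac1{\lambda_1\cdots\lambda_n}\ll(Y|f|)^\epsilon.
\end{equation}

Choose a surjective linear map $u:S_n\to\Z$ that vanishes on $n$
independent vectors of $L$ of lengths $\lambda_1,\dots,\lambda_n$. Put
$u_i=u(x^iy^{n-i})$, and let $J$ be the index of $L\cap\ker u$ in
$\ker u$. Hadamard's inequality gives
\[ \lambda_1\cdots\lambda_n\ge\det(L\cap\ker u)=J\|u\|. \]

Suppose $p\mid q$ and $p\nmid J$. Let $\mathfrak b$ be a basic ideal at
$p$ containing $L$. As $S_n/\mathfrak b_n$ is a $p$-group,
$\mathfrak b$ contains $\ker u$. Thus $S_n/\mathfrak b_n$ is cyclic,
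which rules out type I. In type III we have $p\mid\Delta$. In type II,
$u$ is congruent modulo $p^2$ to a unit multiple of evaluation at $w$.
Then $p^2$ divides every $2\times2$ minor of
\[ \begin{pmatrix}u_0&u_1&\cdots&u_{n-1}\\u_1&u_2&\cdots&u_n\end{pmatrix}. \]
Let $q'$ be the product of the primes in this last case, so that
$q\le Jq'\gcd(q,\Delta)$.

If some minor is nonzero, then $q'^2\le2\|u\|^2$, and therefore
\[ \frac1{\lambda_1\cdots\lambda_n}\ll\frac{\gcd(q,\Delta)}q. \]

If all the minors vanish, then $u$ is, up to sign, evaluation at a
primitive vector $z\in\Z^2$. Writing $|z|$ for its maximum norm, we have
$|z|^n\le\|u\|\le Y^{2n}$. For $p\mid q'$ the vectors $z$ and $w$ define
the same point of $\mathbb{P}^1(\F_p)$, so $p\mid f(z)$. Also
$f(z)\ne0$, since $f$ is irreducible of degree at least 2. As $n\ge2$,
we get
\[ \frac1{\lambda_1\cdots\lambda_n}\le
\frac{\gcd(q,\Delta f(z))}{q\,|z|^2}. \]

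Now (\ref{e:minima}) follows from (\ref{e:gcd}), the divisor bound, and
$\sum_{0<|z|\le Y^2}|z|^{-2}\ll\log Y$.
\end{proof}

\section{The Sieve}\label{s:sieve}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
The number to be estimated is $\sum_q\mu(q)M_f(q,H)$. By Theorem
\ref{thm:tail} and Proposition \ref{p:small} it equals
\[ (2H)^{n+1}\sum_{q\le H}\mu(q)\rho_f(q)+O(H^{n+\epsilon}). \]
Proposition \ref{p:ideals} gives
$\rho_f(q)\ll q^{\epsilon-2}\gcd(q,\Delta)$. So by (\ref{e:gcd}),
extending the sum to all $q$ changes it by $O(H^{\epsilon-1})$.
\end{proof}

To average over $f$ without losing accuracy, we use Proposition
\ref{p:small} to enlarge the two boxes one at a time.

\begin{proof}[Proof of Theorem \ref{thm:pairs}]
Let $T(f,g)$ be the sum of $\mu(q)$ over the $q\le H$ with
$q^2\mid\Res(f,g)$, and set $T(f,g)=0$ if the resultant is zero. By the
divisor bound, $T(f,g)\ll H^\epsilon$ when $|f|,|g|\le H^4$. Put
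\[ E(X,Y)=\frac1{(2X)^{m+1}(2Y)^{n+1}}\sum_{|f|\le X,\ |g|\le Y}T(f,g). \]
By Corollary \ref{c:tail} with $Q=H$, the number we want is
$(2H)^NE(H,H)+O(H^{N-1+\epsilon})$.

Let $f$ be irreducible with $|f|\le H$. For both $Y=H$ and $Y=H^4$,
Proposition \ref{p:small} gives
\[ \frac1{(2Y)^{n+1}}\sum_{|g|\le Y}T(f,g)
=\sum_{q\le H}\mu(q)\rho_f(q)+O(H^{\epsilon-1}). \]
The other $f$ make up a proportion $O(H^{\epsilon-1})$, by Lemma
\ref{l:reducible}. Hence $E(H,H)=E(H,H^4)+O(H^{\epsilon-1})$. Fixing $g$
with $|g|\le H^4$ and varying $f$, the same argument gives
$E(H,H^4)=E(H^4,H^4)+O(H^{\epsilon-1})$.

In the largest box we simply count residue classes modulo $q^2$. The
pairs with zero resultant have proportion $O(H^{-4})$, so
\[ E(H^4,H^4)=\sum_{q\le H}\bigl(\mu(q)\rho(q)+O(q^2/H^4)\bigr). \]
By Corollary \ref{c:density} we have $\rho(q)\ll q^{\epsilon-2}$, and
the sum is $C+O(H^{\epsilon-1})$.
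\end{proof}

\section{The Sylvester Inequality}\label{s:sylvester}

It remains to prove Theorem \ref{thm:tail}. By (\ref{e:content}) we may
assume $f$ is primitive. Put
\[ F=|f|,\qquad s=n-m+1\ge1,\qquad U=fS_{n-m}. \]
The lattice $U$ has rank $s$, and all its minima are $\asymp F$. So
$\det U\asymp F^s$. By Gauss's lemma $\Lambda=S_n/U$ is free of rank
$m$, and we view it inside $U^\perp$ as in Lemma \ref{l:project}.

Let $\fa$ be a homogeneous ideal containing $f$, and suppose
$A\le[S_t:\fa_t]<\infty$ for all $t\ge n$. Let
$\lambda_1\le\dots\le\lambda_m$ be the successive minima of
$L=\fa_n/U\subset\Lambda$. The index in degree $n$ controls only the
product of all the minima. To control the first $j$ of them, we pass to
a higher degree, in which their multiples fill out a nonsingular square
matrix.

\begin{lemma}\label{l:sylvester}
Let $1\le j\le m$ and $c=m-j$. Then
\[ A\ll F^{s+c}\,\lambda_1^c\,\lambda_1\lambda_2\cdots\lambda_j. \]
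\end{lemma}

\begin{proof}
Choose $g_1,\dots,g_j\in\fa_n$ whose projections $v_1,\dots,v_j$ are
independent of lengths $\lambda_1,\dots,\lambda_j$. Let $\theta$ be a
root of $f(x,1)$. The numbers $g_i(\theta,1)$ are linearly independent
over $\Q$ in the field $\Q(\theta)$, which has degree $m$.

If $W$ is a nonzero proper subspace of this field, then
$\dim(W+\theta W)>\dim W$, since otherwise $W$ would be an ideal. Apply
this $c$ times. It shows that for each $i\le j$ the values at
$(\theta,1)$ of the forms
\[ x^ty^{c-t}g_l\qquad(0\le t\le c,\ 1\le l\le i) \]
span a space of dimension at least $c+i$. So we can select forms
$G_1,\dots,G_m$ of this kind with independent values, such that
$G_1,\dots,G_{c+1}$ are multiples of $g_1$, and $G_{c+i}$ is a multiple
of one of $g_1,\dots,g_i$.

Add to these the $s+c$ monomial multiples of $f$ of degree $n+c$. We get
$n+c+1$ independent elements of $\fa_{n+c}$. Their coefficient matrix is
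square, and its determinant is a nonzero multiple of
$[S_{n+c}:\fa_{n+c}]$. Each $g_l-v_l$ is a real polynomial multiple of
$f$. Thus row operations replace every $g_l$ by $v_l$ without changing
the determinant. Hadamard's inequality now gives the bound.
\end{proof}

\begin{lemma}\label{l:count}
For $H\ge F$ we have
\[ Z(L,H)\ll H^mF^s\Bigl(\frac1A+\frac1{H\sqrt A}\Bigr)+H^{m-1}Z(L,1). \]
\end{lemma}

\begin{proof}
Let $j$ be the number of minima that are at most $H$. We may assume
$j\ge1$. Put $c=m-j$ and $P=\prod_{i\le j}H/\lambda_i$, so that
$Z(L,H)\asymp P$. With $B=H/\lambda_1$, Lemma \ref{l:sylvester} gives
\begin{equation}\label{e:P}
P\ll\frac{H^mF^s}A\Bigl(\frac FB\Bigr)^c.
\end{equation}
If $c=0$ we are done. If $c\ge1$ and $\lambda_1\le1$, then
\[ P\le H^j\prod_i\max(1,1/\lambda_i)\ll H^{m-1}Z(L,1). \]

In the remaining case $1\le c\le m-1$ and $1\le B\le H$. Multiply
(\ref{e:P}) by the trivial bound $P\le B^{m-c}$ to obtain
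$P^2\ll H^mF^s\cdot F^cB^{m-2c}/A$. Since $1\le F\le H$ and $s\ge1$,
\[ F^cB^{m-2c}\le F\,H^{\max(c-1,\;m-c-1)}\le F^sH^{m-2}. \]
Therefore $P\ll H^{m-1}F^s/\sqrt A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Only moduli $q\ll H^n$ contribute. For $\fa\in\mathcal{A}(q)$ write
$L_\fa=\fa_n/U$. Proposition \ref{p:ideals} and Lemma \ref{l:project}
give
\[ M_f(q,H)\ll\Bigl(\frac HF\Bigr)^s
\sum_{\fa\in\mathcal{A}(q)}Z(L_\fa,\sqrt{n+1}\,H). \]
Apply Lemma \ref{l:count} with $A=q^2/\gcd(q,\Delta)$, and sum over
$Q<q\ll H^n$. Since $m+s=n+1$, the first two terms contribute
$O(H^{n+1+\epsilon}/Q+H^{n+\epsilon})$ by (\ref{e:gcd}).

For the third term, take a nonzero $v\in\Lambda$ with $\|v\|\le1$, and
lift it to $g\in S_n$. The integer $\Res(f,g)$ is nonzero because
$f\nmid g$. It equals $\Res(f,v)$, so it is $O(H^n)$. If $v\in L_\fa$
with $\fa\in\mathcal{A}(q)$, then $q^2$ divides this integer. Hence $v$
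occurs for only $O(H^\epsilon)$ pairs $(q,\fa)$, and
\[ \sum_q\sum_{\fa\in\mathcal{A}(q)}Z(L_\fa,1)
\ll H^\epsilon Z(\Lambda,1)\ll H^\epsilon F^s. \]
So the third term contributes $O(H^{s+m-1+\epsilon})=O(H^{n+\epsilon})$.
\end{proof}

\section{Resultants in More Variables}\label{s:multi}

We derive Theorem \ref{thm:multi} from a criterion for families of
decomposable forms. In this section implied constants may depend on the
polynomial $R$, and ``almost all'' means all but a proportion $o(1)$ of
the integer points of height at most $H$. We use two known results.

\begin{itemize}
\item \emph{Ekedahl's sieve} (\cite{Ek}, \cite[\S5]{Po}). Take finitely
many integer polynomials with no nonconstant common factor. The points
at which some prime $p>M$ divides all of them have upper density tending
to 0 as $M\to\infty$.
\item \emph{Hilbert's irreducibility theorem} \cite{Co}. If
$R(g,u)\in\Z[g,u]$ is irreducible in $\Q(u)[g]$, then $R(g,u)$ is
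irreducible in $\Q[g]$ for almost all integer vectors $u$.
\end{itemize}

Let $g=(g_1,\dots,g_a)$ and $u=(u_1,\dots,u_b)$, and put $K=\Q(u)$. Let
$R\in\Z[g,u]$ be irreducible of total degree $\delta$, homogeneous in
$u$, and homogeneous of degree $D\ge1$ in $g$. We assume:
\begin{itemize}
\item[(i)] As a form in $g$, the polynomial $R$ is a product of linear
forms over $\overline K$.
\item[(ii)] The space $V=\{v\in K^a:\sum v_i\,\partial R/\partial g_i=0\}$
is spanned by vectors whose entries are integral linear forms in $u$.
\end{itemize}
Note that $V\otimes\overline K$ is the common kernel of the linear
factors. Put $r=a-\dim V$. Scale the Pl\"ucker coordinates of $V$ to a
vector $\Pi(u)$ of integer polynomials with no common factor. They are
homogeneous of one degree, which we call $\gamma$.

\begin{theorem}\label{thm:criterion}
If $k\ge2$ and $k(r+\gamma)>\delta$, then $R$ has the expected density
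of $k$-free values.
\end{theorem}

Write $R_u=R(\,\cdot\,,u)$. We first describe a typical member of the
family.

\begin{lemma}\label{l:typical}
Fix $\eta>0$. For almost all $u$, the integer zeros of $R_u$ form a
lattice $U$ such that $\Z^a/U$ is free of rank $r$ and $R_u$ is
invariant under translation by $U$. The successive minima of $U$ are
$O(H)$, and $\det U\ge H^{\gamma-\eta}$.
\end{lemma}

\begin{proof}
For $u$ outside a hypersurface, the vectors in (ii) specialize to a
spanning set for the common kernel $V_u$ of the linear factors of $R_u$,
and $\Pi(u)$ is a nonzero Pl\"ucker vector of $V_u$. For almost all $u$
the form $R_u$ is also irreducible. Its linear factors are then
conjugate, so every rational zero lies in $V_u$. Thus $U=V_u\cap\Z^a$,
and only the bound on
\[ \det U=\|\Pi(u)\|/\gcd\Pi(u) \]
remains to be proved.

The real zeros of $\Pi$ have measure zero, so by homogeneity
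$\|\Pi(u)\|\ge H^{\gamma-\eta/2}$ for almost all $u$. For large $M$,
Ekedahl's sieve shows that $\gcd\Pi(u)$ has no prime factor above $M$,
outside a set of small upper density. For each $p\le M$, the density of
$p^t\mid\gcd\Pi(u)$ tends to 0 as $t\to\infty$, because the $p$-adic
zeros of $\Pi$ have measure zero. So the gcd is bounded outside a set of
arbitrarily small upper density. In particular it is at most
$H^{\eta/2}$ for almost all $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The zeros of $R$ have density 0. By the Chinese remainder theorem, we
must show that the points where $R\ne0$ and $p^k\mid R$ for some $p>M$
have upper density tending to 0 as $M\to\infty$.

We may assume $R$ involves $g_1$. Then $R$ and $\partial R/\partial g_1$
are coprime, so Ekedahl's sieve lets us assume
$p\nmid\partial R/\partial g_1$. Given the other coordinates, $g_1$ then
lies in at most $D$ classes modulo $p^2$. So the primes
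$M<p\le H^{1/2}$ contribute a proportion $O(1/M)$. We are left with
\begin{equation}\label{e:range}
H^{1/2}<p\ll H^{\delta/k}.
\end{equation}

Choose $0<\eta<1/2$ with $\delta/k<r+\gamma-(2r+1)\eta$, and put
$h=H^{1-2\eta}$. Fix $u$ as in Lemma \ref{l:typical}. Then $R_u$ is an
integral form on $\Lambda=\Z^a/U$. Call $v\in\Lambda$ \emph{bad for $p$}
if $\|v\|\le\sqrt a\,H$, the value $R_u(v)$ is divisible by $p^2$, and
the gradient of $R_u$ at $v$ is nonzero modulo $p$. By Lemma
\ref{l:project}, it suffices to show that $O(H^{r-\eta}\det U)$ vectors
are bad for some $p$ in the range (\ref{e:range}).

Being a product of linear forms is a closed condition over $\Z$. So
$R_u$ splits into linear factors over $\overline{\F}_p$. A bad vector
lies on exactly one factor $\ell$, which has multiplicity 1. By
uniqueness $\ell$ is defined over $\F_p$. Its kernel is a lattice
$L\subset\Lambda$ of index $p$, on which $p$ divides $R_u$. There are at
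most $D$ such lattices for each $p$. Let $\lambda_i$ be the successive
minima of $L$. We have
\[ \lambda_1^r\ll p/\det U\ll H^{\delta/k-\gamma+\eta}=o(h^r). \]
Hence $\lambda_1\le h$ for large $H$, and
$Z(L,h)\asymp\prod\max(1,h/\lambda_i)$. We claim that
\begin{equation}\label{e:claim}
\#\{v\in L: v\text{ is bad for }p\}\ll H^{(2r-1)\eta}\,Z(L,h).
\end{equation}

Each factor $\max(1,H/\lambda_i)$ is at most
$H^{2\eta}\max(1,h/\lambda_i)$. If $\lambda_r>H^{1-\eta}$, the last
factor is at most $H^\eta$. Then (\ref{e:claim}) holds even when we
count all vectors of $L$ of length $O(H)$.

Suppose $\lambda_r\le H^{1-\eta}$. Take coordinates $y_1,\dots,y_r$ on
$\Lambda$ in which $\ell$ is a multiple of $y_1$. Write
$R_u=y_1G+pG'$ with integral $G,G'$, where $G(0,y_2,\dots,y_r)$ is
nonzero modulo $p$. On $L$ we have $y_1=pz$, and
\[ R_u/p\equiv z\,G(0,y_2,\dots,y_r)+G'(0,y_2,\dots,y_r)\pmod p. \]
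So $R_u/p$ is a polynomial on $L$ of degree at most $D$ which is nonzero
modulo $p$. In the basis of Proposition \ref{p:lattice}(b), the bad
vectors lie in a box with sides $\asymp H/\lambda_i\ge H^\eta$. By
induction on the number of variables, such a polynomial vanishes modulo
$p$ on a proportion $O(p^{-1}+H^{-\eta})=O(H^{-\eta})$ of this box. This
proves (\ref{e:claim}).

Finally, a nonzero $v\in\Lambda$ with $\|v\|\le h$ has
$0<|R_u(v)|\ll H^\delta$. This value has $O(1)$ prime factors above
$H^{1/2}$, so $v$ lies in $O(1)$ of the lattices $L$. Thus
\[ \sum_p\sum_LZ(L,h)\ll Z(\Lambda,h)\ll H^{r-2r\eta}\det U. \]
Summing (\ref{e:claim}) gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Let $g$ be the coefficients of $f_0$ and $u$ those of $f_1,\dots,f_\nu$.
The resultant is irreducible, of degree $\delta_i=\prod_{j\ne i}d_j$ in
$f_i$. By Poisson's formula it is, as a form in $f_0$, proportional to
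the product of the values of $f_0$ at the $D=d_1\cdots d_\nu$ common
zeros of $f_1,\dots,f_\nu$ \cite[Chapter 13]{GKZ}. The generic complete
intersection ideal $I=(f_1,\dots,f_\nu)$ is radical. So $V=I_{d_0}$, and
(i) and (ii) hold.

For $1\le i\le\nu$, let $I^{(i)}$ be generated by the same forms with
$f_i$ omitted. Let $\chi$ and $\chi_i$ be the Hilbert functions of the
quotients by $I$ and $I^{(i)}$. We claim that
\begin{equation}\label{e:hilbert}
r=\chi(d_0),\qquad\gamma=\sum_{i=1}^\nu\chi_i(d_0-d_i).
\end{equation}
The first equality is clear. For the second, $\Pi$ is homogeneous in
each $f_i$, and we compute its degree over the algebraic closure of the
field generated by the other coefficients. By Bertini's theorem the
quotient by $I^{(i)}$ is a domain of dimension 2. Choose forms
$e_1,\dots,e_t$ giving a basis of it in degree $d_0-d_i$, so that
$t=\chi_i(d_0-d_i)$. Wedge a basis of $I^{(i)}_{d_0}$ with
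$f_ie_1,\dots,f_ie_t$. This is a Pl\"ucker vector of $V$ of degree $t$
in $f_i$. It vanishes only when $f_i\in I^{(i)}$, a condition of
codimension $\chi_i(d_i)\ge2$. So its entries have no common factor, and
it is a constant multiple of $\Pi$. This proves (\ref{e:hilbert}).

From the Hilbert series of a complete intersection, $\chi_i(d)$ counts
the integer vectors $(t_j)_{0\le j\le\nu,\;j\ne i}$ with
\[ t_0\ge0,\qquad0\le t_j<d_j\ \ (j\ge1),\qquad\textstyle\sum t_j\le d. \]
The real simplex $t_j\ge0$, $\sum t_j/d_j<1$ has volume
$\delta_i/\nu!$. Since $d_0$ is the largest degree, rounding any of its
points down gives a vector counted by $\chi_i(d_0)$. The vector
$(d_0,0,\dots,0)$ is counted too, and does not arise in this way. Hence
$\chi_i(d_0)>\delta_i/\nu!$. As $\delta_\nu$ is the largest of the
$\delta_i$,
\[ r+\gamma\ge\chi(d_0)+\chi_\nu(d_0-d_\nu)=\chi_\nu(d_0)
>\frac{\delta_\nu}{\nu!}\ge\frac\delta{(\nu+1)!}. \]
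Theorem \ref{thm:criterion} now gives the first assertion.

For the second, put $\sigma=d_1+\dots+d_\nu$ and suppose
$d_0\ge\sigma+d_1$. Then $\chi(d_0)=D$. Summing the number of choices
for $t_0$ over the other coordinates gives
\[ \chi_i(d_0-d_i)\ge\frac D{d_i}\Bigl(d_0-\frac{\sigma+d_i}2\Bigr). \]
Since $\delta=D+\sum_{i\ge1}d_0D/d_i$, we find
\[ 2(r+\gamma)-\delta\ge D+\sum_{i=1}^\nu\frac D{d_i}(d_0-\sigma-d_i)>0.
\qedhere \]
\end{proof}

The criterion applies to Chow forms as well.

\begin{corollary}
Let $X\subset\mathbb{P}^{a-1}$ be a geometrically irreducible variety
over $\Q$, of dimension $\nu\ge1$ and degree $D$, not contained in a
hyperplane. Its primitive integral Chow form, viewed as a polynomial in
$\nu+1$ linear forms, has the expected density of $k$-free values if
$k\ge2$ and $ka>(\nu+1)D$. In particular this holds for all $k\ge6$ for
the sparse resultant of three polynomials supported on the lattice
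points of any one lattice polygon.
\end{corollary}

\begin{proof}
The Chow form has total degree $(\nu+1)D$. As a form in $f_0$, it is
proportional to the product of the values of $f_0$ on
$X\cap\{f_1=\dots=f_\nu=0\}$ \cite[Chapter 3]{GKZ}. These points span
the linear space $f_1=\dots=f_\nu=0$ \cite[Proposition 18.10]{Ha}. So
$V$ is the span of $f_1,\dots,f_\nu$, which gives $r=a-\nu$ and
$\gamma=\nu$. Now apply Theorem \ref{thm:criterion}.

The sparse resultant of a polygon is the Chow form of its toric surface
\cite[Chapter 8]{GKZ}. Here $a$ is the number of lattice points and $D$
is twice the area. Pick's formula gives $D<2a$, so $3D<6a$.
\end{proof}

\section{Future Work}\label{s:future}

The main case left open is squarefree values for three ternary forms of
the same large degree $d$. The primes to be excluded reach $H^{3d^2/2}$,
while the lattices of Section \ref{s:multi} are guaranteed to contain
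short vectors only up to about $H^{d^2/2}$. Closing this gap will
probably require varying the three forms together.

For binary forms, one may ask whether the factor $H^\epsilon$ can be
removed from Theorem \ref{thm:pairs}. It would also be interesting to
find an analogue of Lemma \ref{l:sylvester} for the discriminant, where
the two forms are partial derivatives of one form and neither can be
held fixed.

Finally, our estimates concern divisibility by squares and say nothing
about the parity of the number of prime factors. They do not give an
asymptotic formula for prime resultants, or cancellation in the sum of
$\mu(\Res(f,g))$.

\end{document}
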